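\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{weyl}{Weyl's Inequality}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}

\begin{document}

\title[Diophantine inequalities of odd degree]{Polynomial bounds for Schmidt's theorem on Diophantine inequalities of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w_d(R,E)$ be the least $s$ such that any $R$ real forms of odd degree at most $d$ in $s$ variables are simultaneously $O(N^{-E})$ at some non-zero integer point of size at most $N$. Schmidt showed in 1980 that $w_d(R,E)$ is finite. We prove that
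\[ w_d(R,E) \leq (2RE)^{C_d}. \]
We also prove that $R$ integral forms of odd degree at most $d$ and height at most $H$ have a non-trivial common zero of size at most $H^{\eps}$ as soon as there are $(2R/\eps)^{C_d}$ variables.
\end{abstract}

\maketitle

\section{Introduction}

\textsc{notational convention.} We write $c$ and $C$ for small and large positive constants, whose values may change from one occurrence to the next. They may depend on the degree under discussion (called $d$ or $k$) and on nothing else, and the same goes for implied constants unless we say otherwise. We write $|x|$ for the largest absolute value of an entry of a vector or matrix $x$, and $|F|$ for the largest absolute value of a coefficient of a form $F$.

Let $d,R,E$ be positive integers. Let $w_d(R,E)$ be the least $s$ with the following property: if $F_1,\dots,F_R$ are real forms of odd degree at most $d$ in $s$ variables, and $N \geq 1$, then there is a non-zero $x \in \Z^s$ with
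\[ |x| \leq N, \qquad |F_i(x)| \ll_{d,R,E} N^{-E}|F_i| \quad (i = 1,\dots,R). \]
In particular, the inequalities $|F_i(x)| < 1$ have a non-trivial common solution in integers whenever $s \geq w_d(R,1)$. No non-singularity hypothesis is made.

Birch \cite{birch} proved in 1957 that \emph{rational} forms of odd degree in sufficiently many variables have a non-trivial common zero. Real coefficients are much harder to handle. Pitman \cite{pitman} dealt with one cubic inequality in 1968, and in 1980 Schmidt \cite{schmidt-odd}, building on his work on additive forms \cite{schmidt-additive}, proved that
\[ w_d(R,E) < \infty \]
in all cases. He gave no explicit bound.

The quantitative results on Schmidt's theorem that we know of concern cubic forms. Freeman \cite{freeman-one} showed that one cubic inequality is soluble in about $3.6 \times 10^8$ variables, a figure slightly reduced by Chow \cite{chow}. For $R$ cubic inequalities, Freeman \cite{freeman-systems} showed that it is enough to have
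\begin{equation}\label{freeman}
s \geq (10R)^{(10R)^5}.
\end{equation}
More is known about Birch's theorem. Wooley \cite{wooley} made it explicit, with bounds of recursive type, and Lampert, Snowden and Ziegler \cite{lsz} recently proved that $(2R)^{C_d}$ variables suffice. For cubic forms Dietmann and Wooley \cite{dw} need only $30R^2+1$. The argument of \cite{lsz} proceeds through the Zariski density of rational points. It gives no bound on the size of the zero, and so does not apply to inequalities.

Our purpose is to give a polynomial bound in Schmidt's theorem, in every degree.

\begin{theorem}[Main theorem]\label{main}
Let $F_1,\dots,F_R$ be real forms of odd degree at most $d$ in $s \geq (2RE)^{C_d}$ variables. Then for every real $N \geq 1$ there is a non-zero $x \in \Z^s$ with $|x| \leq N$ and
\[ |F_i(x)| \leq (2N)^{-E}|F_i| \qquad (i=1,\dots,R). \]
In particular $w_d(R,E) \leq (2RE)^{C_d}$.
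\end{theorem}

There is a companion result for equations, whose qualitative form is also in \cite{schmidt-odd}.

\begin{theorem}[Small zeros]\label{small}
Let $H \geq 2$, $0 < \eps \leq 1$ and $m \geq 1$. Let $F_1,\dots,F_R$ be integral forms of odd degree at most $d$ in $s \geq (2Rm/\eps)^{C_d}$ variables, with $|F_i| \leq H$. Then the $F_i$ all vanish on the span of $m$ linearly independent vectors $x_1,\dots,x_m \in \Z^s$ with $|x_j| \leq H^{\eps}$.
\end{theorem}

Thus a form of odd degree in $s \geq C$ variables has a non-trivial zero of size at most $H^{s^{-c}}$. There is no implied constant in the theorem, and the choice $\eps = 1/\log_2(2H)$ shows that $(2R\log_2(2H))^{C_d}$ variables guarantee a non-trivial common zero in $\{-1,0,1\}^s$.

One cannot do better than a polynomial in Theorem \ref{main}. For $s > R$ there are real linear forms $L_1,\dots,L_R$ for which $|x|^{(s-R)/R}\max_i |L_i(x)|$ is bounded below on $\Z^s \setminus\{0\}$ (see \cite[Chapter II]{schmidt-book}). Taking $d$th powers, we see that for odd $d$
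\[ w_d(R,E) \geq R(1+E/d). \]
Our exponent $C_d$ is effective but large, and we claim no improvement on \cite{chow,freeman-one} for a single cubic inequality.

We now describe the proof. The diagonalisation method of Brauer \cite{brauer} and Birch chooses vectors one after another, aiming to remove the cross terms between them. Some cross terms have even degree in the newest vector. These may be definite, and the cost of getting round them is what makes the method so inefficient. We do not ask that these terms vanish, but only that they be symmetric.

\begin{definition}[Invariant forms and block maps]
A form is \emph{invariant} if it is unchanged by all permutations and sign changes of its variables. A linear map $A : \Z^m \to \Z^s$ is a \emph{block map} if its columns are non-zero, have pairwise disjoint supports, and all have the same entries up to order and sign.
\end{definition}

An invariant form of odd degree is zero. The following statement makes sense in all degrees, and this allows it to be proved by induction.

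\begin{proposition}[Symmetrisation]\label{symm}
Let $H \geq 2$, $0 < \eps \leq 1$ and $m \geq 1$. Let $F_1,\dots,F_R$ be integral forms of degree at most $d$ in $s \geq (2Rm/\eps)^{C_d}$ variables, with $|F_i| \leq H$. Then there is a block map $A : \Z^m \to \Z^s$ with $|A| \leq H^{\eps}$ such that every $F_i \circ A$ is invariant.
\end{proposition}

\begin{proof}[Deduction of Theorems \ref{main} and \ref{small} from Proposition \ref{symm}]
For Theorem \ref{small}, take the $x_j$ to be the columns of $A$. For Theorem \ref{main} we may assume that $|F_i| = 1$ for each $i$. Put
\[ H := s^d(2N)^{E+d}, \qquad \eps := \frac{1}{2(E+d+d\log_2 s)}, \]
so that $H^{\eps} \leq \sqrt{2N}$. Round the coefficients of $HF_i$ towards zero to get an integral form $G_i$. If the exponent in Theorem \ref{main} is large enough, then Theorem \ref{small} applies to the $G_i$ with this $\eps$ and with $m=1$. It gives a non-trivial common zero $x$ with $|x| \leq \lfloor \sqrt{2N} \rfloor \leq N$. Each form has at most $s^d$ coefficients, and so
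\[ |F_i(x)| = |F_i(x) - H^{-1}G_i(x)| \leq s^dN^d/H \leq (2N)^{-E}. \qedhere \]
\end{proof}

Proposition \ref{symm} is proved in \S\ref{symm-sec}. The invariant forms of degree less than $d$ span a space of bounded dimension, however many variables they have. For this reason all the cross terms can be collected into just $O(R)$ forms of lower degree. The diagonal terms are handled by an arithmetic analogue of Tverberg's theorem \cite{tverberg}, in which the weights are $k$th powers of small positive integers. In \S\ref{equal-sec} we reduce this to two special cases. The first, with many parts but $k=1$, is treated in \S\ref{linear-sec}. The second, with two parts but arbitrary $k$, is the only place where exponential sums appear, and is treated in the appendix.

Two related results should be mentioned. Knill, Laflamme and Viola \cite{klv} combined diagonalisation with Tverberg's theorem to make several Hermitian forms scalar on a subspace. Dol'nikov and Karasev \cite{dk} used topology to find real subspaces on which a form is invariant under a large finite group. Neither argument is concerned with integer points or their size.

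\begin{remark}
Proposition \ref{symm} also gives small zeros of forms of \emph{any} positive degrees at most $d$ over a totally imaginary number field $K$. By Peck's theorem \cite{peck}, for some $m = m(K,d)$ there is a non-zero $t \in \mathcal{O}_K^m$ whose first $d$ power sums vanish. Every invariant form of degree between $1$ and $d$ vanishes at $t$. One applies the proposition to the components of the forms in an integral basis, and takes $x = At$.
\end{remark}

\section{General notation}\label{notation-sec}

We write $[n] := \{1,\dots,n\}$ and $e(\theta) := e^{2\pi i\theta}$. The distance from $\theta$ to $\Z$ is $\|\theta\|_{\R/\Z}$, and $\E$ denotes an average or expectation. We write $\|\cdot\|_2$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix. If $F$ is a form, $\|F\|_1$ is the sum of the absolute values of its coefficients.

Logarithms will be absorbed by means of the following remark: for every $C$ there is a $C'$ such that, when $X \geq 1$,
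\begin{equation}\label{logs}
n \geq (2X)^{C'} \quad \text{implies} \quad n \geq (2X\log_2(2n))^{C}.
\end{equation}

\begin{lemma}[Properties of block maps]\label{block}
Let $A$ and $B$ be block maps and let $F$ be a form, all of compatible dimensions.
\begin{itemize}
\item[(i)] $AB$ is a block map, and $|AB| = |A||B|$.
\item[(ii)] $\|F \circ A\|_1 \leq |A|^{\deg F}\|F\|_1$. This holds for any matrix $A$ with at most one non-zero entry in each row.
\item[(iii)] If $F$ is invariant then so is $F \circ A$.
\end{itemize}
\end{lemma}

\begin{proof}
The columns of $AB$ have disjoint supports. Up to sign, the non-zero entries of each are the products of a non-zero entry of the first column of $A$ with one of the first column of $B$. This gives (i). For (ii), note that $A$ takes each monomial to a multiple of a monomial. For (iii), an invariant form is a polynomial in the power sums $\sum_i x_i^{2a}$. As the columns of $A$ agree up to order and sign, each such sum pulls back to a multiple of the corresponding power sum.
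\end{proof}

\section{Symmetrising a system of forms}\label{symm-sec}

In this section we deduce Proposition \ref{symm} from the following result.

\begin{proposition}[Arithmetic Tverberg theorem]\label{tverberg}
Let $k,K,M$ be positive integers, let $H \geq 2$ and let $0 < \eps \leq 1$. Suppose that $a_1,\dots,a_n \in \Z^K$ satisfy $|a_j| \leq H$, and that $n \geq (2KM/\eps)^{C}$. Then there are disjoint non-empty sets $B_1,\dots,B_M \subseteq [n]$ and integers $1 \leq \lambda_j \leq H^{\eps}$ such that
\[ \sum_{j \in B_1} \lambda_j^k a_j = \dots = \sum_{j \in B_M} \lambda_j^k a_j. \]
\end{proposition}

We shall use this to manufacture $M$ copies of one form, and then average the copies over signed permutations. The whole group of signed permutations is far too large, but a small part of it does the same job.

\begin{lemma}[Small averaging sets]\label{design}
Let $m \geq d \geq 1$. There are $m \times m$ signed permutation matrices $g_1,\dots,g_M$, with $1 \leq M \leq (2m)^C$, such that $\sum_i F \circ g_i$ is invariant for every form $F$ of degree $d$ in $m$ variables.
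\end{lemma}

\begin{proof}
Kuperberg, Lovett and Peled \cite[Theorems 1.1 and 1.6]{klp} prove that there are a set of sign vectors in $\{\pm 1\}^m$ and a set of permutations of $[m]$, both non-empty and of size at most $(Cm)^{Cd}$, with the following property. At any $d$ distinct indices, a random member of the set has the same distribution as a uniformly random sign vector or permutation respectively. Let the $g_i$ be formed from all pairs consisting of one member of each set. A monomial of degree $d$ involves at most $d$ variables, so its average over the $g_i$ equals its average over all signed permutations.
\end{proof}

\begin{proof}[Proof of Proposition \ref{symm} assuming Proposition \ref{tverberg}]
We use induction on $d$, the case $d = 0$ being trivial. Let $d \geq 1$. It is enough to work under the stronger hypothesis $\|F_i\|_1 \leq H$. Indeed in general $\|F_i\|_1 \leq s^dH \leq H^{1+d\log_2 s}$, and by \eqref{logs} we can afford to divide $\eps$ by $1+d\log_2 s$. Set
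\[ N := H^{\eps/3}, \qquad H_1 := H^{d+1}, \qquad \eps_1 := \eps/(3d+3), \]
so that $H_1^{\eps_1} = N$ and $N^{2d}H \leq H_1$. The inductive hypothesis and Proposition \ref{tverberg} will always be applied with $H_1$ and $\eps_1$.

Write $s_*(R',m') := \lceil (2R'm'/\eps_1)^{C_{d-1}} \rceil$, and choose parameters in the following order. Let $m_1 := \max(d, s_*(2^dR,m))$. Let $g_1,\dots,g_M$ be the $m_1 \times m_1$ matrices of Lemma \ref{design}. Finally let
\[ n := \lceil (2Rm_1^dM/\eps_1)^{C} \rceil, \qquad s_1 := s_*\big(R(nm_1+1)^d, m_1\big), \]
where $C$ comes from Proposition \ref{tverberg} with $k=d$. Each of $m_1,M,n,s_1$ is at most a power of $2Rm/\eps$ depending only on $d$. We may therefore assume that $s \geq ns_1$, and fix $n$ disjoint sets of $s_1$ coordinates. Let $V_j \subseteq \Z^s$ consist of the vectors supported on the $j$th set. Let $\mathcal{F}$ be the collection of those $F_i$ whose degree is exactly $d$.

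\emph{Step 1: the cross terms.} We choose block maps $A_j : \Z^{m_1} \to V_j$ with $|A_j| \leq N$, for $j = 1,\dots,n$ in turn. Suppose that $A_1,\dots,A_{j-1}$ have been chosen. For $F \in \mathcal{F}$ and $y \in V_j$, expand
\[ F(A_1z_1 + \dots + A_{j-1}z_{j-1} + y) \]
as a polynomial in the coordinates of $z_1,\dots,z_{j-1} \in \Z^{m_1}$. The coefficient of each monomial of degree between $1$ and $d-1$ is an integral form in $y$ of degree between $1$ and $d-1$, with coefficients at most $N^dH \leq H_1$. There are at most $R(nm_1+1)^d$ such forms in all. By the inductive hypothesis we can choose $A_j$ so that they all become invariant on putting $y = A_jz_j$.

Let $\nu$ run over the partitions into even parts whose sum $|\nu|$ satisfies $0 < |\nu| < d$. There are fewer than $2^d$ of them. Let $\sigma_\nu(z)$ be the sum of the distinct monomials obtained from $z^{\nu}$ by permuting the $m_1$ variables. An invariant form of degree between $1$ and $d-1$ is a linear combination of the $\sigma_\nu$, in which the coefficient of $\sigma_\nu$ is that of $z^{\nu}$. Sorting monomials according to the last of $z_1,\dots,z_n$ that they involve, we obtain for each $F \in \mathcal{F}$ an identity
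\begin{equation}\label{triangular}
F\Big(\sum_{j=1}^n A_jz_j\Big) = \sum_{j=1}^n F(A_jz_j) + \sum_{j=1}^n \sum_{\nu} \sigma_\nu(z_j)\, G_{F,j,\nu}(z_1,\dots,z_{j-1}),
\end{equation}
where $G_{F,j,\nu}$ is an integral form of degree $d-|\nu|$. The coefficients of the $G_{F,j,\nu}$ are the coefficients of distinct monomials on the left, and so
\begin{equation}\label{g-bound}
\sum_{j,\nu} \|G_{F,j,\nu}\|_1 \leq N^dH.
\end{equation}

\emph{Step 2: the diagonal terms.} List the coefficients of the forms $F \circ A_j$, $F \in \mathcal{F}$, as a vector $a_j \in \Z^{Rm_1^d}$, padding with zeros if necessary. Then $|a_j| \leq H_1$. Proposition \ref{tverberg} provides disjoint non-empty sets $B_1,\dots,B_M \subseteq [n]$ and integers $1 \leq \lambda_j \leq N$ such that, for each $F \in \mathcal{F}$, the form
\[ F^* := \sum_{j \in B_i} \lambda_j^d\, F \circ A_j \]
does not depend on $i$. Define $A : \Z^{m_1} \to \Z^s$ by
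\[ A := \sum_{i=1}^M \sum_{j \in B_i} \lambda_j A_j g_i. \]
The summands are block maps into disjoint sets of coordinates. Hence $A$ is a block map, and $|A| \leq N^2$.

In \eqref{triangular} put $z_j = \lambda_jg_iz$ when $j \in B_i$. For the remaining $j$ put $z_j = 0$ and $\lambda_j=0$. Since $\sigma_\nu$ is invariant, we have $\sigma_\nu(z_j) = \lambda_j^{|\nu|}\sigma_\nu(z)$ for every $j$. Therefore
\begin{equation}\label{collapsed}
F(Az) = \sum_{i=1}^M F^*(g_iz) + \sum_{\nu} \sigma_\nu(z)\, G_{F,\nu}(z),
\end{equation}
where $G_{F,\nu}(z) := \sum_j \lambda_j^{|\nu|}G_{F,j,\nu}(z_1,\dots,z_{j-1})$. This is an integral form of degree less than $d$, and $\|G_{F,\nu}\|_1 \leq N^{2d}H \leq H_1$ by \eqref{g-bound} and Lemma \ref{block}(ii). The first sum in \eqref{collapsed} is invariant by Lemma \ref{design}.

\emph{Step 3: the remaining forms.} Consider the forms $G_{F,\nu}$, together with the forms $F_i \circ A$ for which $\deg F_i < d$. All have degree less than $d$ and coefficients at most $H_1$. There are at most $2^dR$ of them, a number which does not depend on $m_1$ or $n$. By the choice of $m_1$, there is a block map $B : \Z^m \to \Z^{m_1}$ with $|B| \leq N$ which makes them all invariant. By \eqref{collapsed} and Lemma \ref{block}(iii), the form $F \circ AB$ is then invariant for each $F \in \mathcal{F}$ as well. Since $AB$ is a block map with $|AB| \leq N^3 = H^{\eps}$, the induction is complete.
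\end{proof}

\section{Equal sums of powers}\label{equal-sec}

We are left with Proposition \ref{tverberg}, which we shall reduce to a statement about positive integers.

\begin{definition}[Definition of $n_k(M,\eps)$]
For $0 < \eps \leq 1$, let $n_k(M,\eps)$ be the least $n$ with the following property. For every $H \geq 2$ and all integers $a_1,\dots,a_n \in [1,H]$, there are disjoint non-empty sets $B_1,\dots,B_M \subseteq [n]$ and integers $1 \leq \lambda_j \leq H^{\eps}$ for which the $M$ sums $\sum_{j \in B_i}\lambda_j^ka_j$ are equal.
\end{definition}

Here are the two special cases mentioned in the introduction.

\begin{proposition}[Many linear sums]\label{linear}
We have $n_1(M,\eps) \leq \lceil 40M/\eps \rceil^{11}$.
\end{proposition}

\begin{proposition}[Two sums of powers]\label{two}
We have $n_k(2,\eps) \leq C\eps^{-3}$.
\end{proposition}

They are proved in \S\ref{linear-sec} and Appendix \ref{app} respectively. Iterating the second alone would cost a power of $1/\eps$ each time $M$ is doubled, which is too much. We iterate it only until Waring's problem allows us to switch to the first.

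\begin{lemma}[Composition]\label{compose}
Suppose that $n := n_k(g,\eps/2)$ is finite, and put $\eps' := \eps/(2k+2+2\log_2 n)$.
\begin{itemize}
\item[(i)] We have $n_k(2g,\eps) \leq n \cdot n_k(2,\eps')$.
\item[(ii)] If every positive integer is a sum of at most $g$ positive $k$th powers, then $n_k(M,\eps) \leq n \cdot n_1(M,\eps')$ for all $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide the $a_j$ into batches of size $n$. In the $l$th batch we find an integer $b_l$ with $g$ representations $\sum \lambda_j^ka_j$ on disjoint non-empty sets, where $1 \leq \lambda_j \leq H^{\eps/2}$. We have $1 \leq b_l \leq nH^{k+1} \leq H'$, where $H' := H^{k+1+\log_2 n}$, and $(H')^{\eps'} = H^{\eps/2}$.

For (i), find two equal sums $\sum \mu_l^kb_l$ on disjoint sets of batches, with $1 \leq \mu_l \leq H^{\eps/2}$. For each $i \in [g]$, substitute the $i$th representation of every $b_l$ into both sums. This gives $2g$ equal sums on disjoint sets.

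For (ii), find $M$ equal sums $\sum \mu_lb_l$ on disjoint sets of batches, with $1 \leq \mu_l \leq H^{\eps/2}$. Write $\mu_l = \sum_i \mu_{l,i}^k$ with at most $g$ terms and $1 \leq \mu_{l,i} \leq H^{\eps/2}$. In the term $\mu_{l,i}^kb_l$, substitute the $i$th representation of $b_l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tverberg} assuming Propositions \ref{linear} and \ref{two}]
By Hilbert's solution of Waring's problem \cite{hilbert}, the hypothesis of Lemma \ref{compose}(ii) holds for some power of two $g$ depending only on $k$. Proposition \ref{two} and a bounded number of applications of Lemma \ref{compose}(i) give $n_k(g,\eps) \leq (2/\eps)^C$. Lemma \ref{compose}(ii) and Proposition \ref{linear} then give
\begin{equation}\label{scalar}
n_k(M,\eps) \leq (2M/\eps)^C.
\end{equation}

Now let $a_j = (a_{j,0},\dots,a_{j,K-1})$ be as in Proposition \ref{tverberg}. Put
\[ Q := \lceil 4nH^{k+1} \rceil, \qquad \tilde a_j := Q^K + \sum_{l=0}^{K-1} a_{j,l}Q^l. \]
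Then $1 \leq \tilde a_j \leq 2Q^K \leq H^{Y}$, where $Y := K(k+5+\log_2 n)$. By \eqref{logs} and \eqref{scalar} we may assume that $n \geq n_k(M,\eps/Y)$. Hence there are $M$ equal sums $\sum_{j \in B_i}\lambda_j^k\tilde a_j$ on disjoint non-empty sets, with $1 \leq \lambda_j \leq H^{\eps}$. The difference of any two of them has the form $\sum_{l=0}^K u_lQ^l$ with integers $|u_l| \leq nH^{k+1} < Q$. It vanishes, so every $u_l$ is zero. Thus the sums $\sum_{j \in B_i}\lambda_j^ka_j$ agree in every coordinate.
\end{proof}

\section{Many equal linear sums}\label{linear-sec}

In this section we prove Proposition \ref{linear}. We may assume that $M \geq 2$. Let
\[ L := \lceil 40M/\eps \rceil, \qquad n := L^{11}, \qquad \ell := 2L, \qquad P := \lceil H^{1/L} \rceil, \]
and let $a_1,\dots,a_n$ be integers in $[1,H]$. Note that $H \leq P^L$.

When $P \leq n$ we can take every $\lambda_j$ to be $1$, by an argument of the kind used by Erd\H{o}s and S\'ark\"ozy \cite{es}. There are at least $(n/\ell)^{\ell}$ sets $B \subseteq [n]$ of size $\ell$, and their sums $\sum_{j \in B}a_j$ lie in $[1,\ell n^L]$. Some sum is therefore attained by at least $n^L\ell^{-\ell-1} > \ell!\,M^{\ell}$ sets. By the sunflower lemma of Erd\H{o}s and Rado \cite{er}, any family of more than $\ell!\,(M-1)^{\ell}$ sets of size $\ell$ has $M$ members whose pairwise intersections are all the same. Deleting the common intersection gives the required $B_1,\dots,B_M$.

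From now on $P > n$, which implies that $P \leq H^{2/L}$. We first replace the $a_j$ by short vectors. We then solve the problem approximately for these vectors, and finally absorb the error using indices set aside for the purpose.

\begin{definition}[Spanning]
A set $B \subseteq [n]$ \emph{spans} $j \in [n]$ if $qa_j = \sum_{i \in B}u_ia_i$ for some integers $1 \leq q \leq P$ and $|u_i| \leq P$, with at most $\ell$ of the $u_i$ non-zero. A sequence of indices is \emph{free} if no term is spanned by the set of its predecessors.
\end{definition}

A free sequence has fewer than $\ell$ terms. For if $j_1,\dots,j_\ell$ were free, then the $(P+1)^{\ell}$ sums $\sum_i u_ia_{j_i}$ with $0 \leq u_i \leq P$ would be distinct, and yet they lie in $[0,\ell P^{L+1}]$.

\begin{lemma}[Robust spanning]\label{robust}
There is a set $J \subseteq [n]$ with $|J| \geq n/2$ such that, whenever $|Z| \leq n/(2\ell)$, the set $J \setminus Z$ spans every element of $J$.
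\end{lemma}

\begin{proof}
Begin with $J = [n]$. If some $j \in J$ is not spanned by $J \setminus Z$, where $|Z| \leq n/(2\ell)$, record $j$ and replace $J$ by $J \setminus Z$. The recorded indices, read backwards, form a free sequence. Hence the process stops after fewer than $\ell$ steps.
\end{proof}

For $i = 1,\dots,M$ in turn, let $S_i$ be the set of terms of a maximal free sequence in $J \setminus (S_1 \cup \dots \cup S_{i-1})$. Put $S := S_1 \cup \dots \cup S_M$ and $J_0 := J \setminus S$, so that $|S| \leq M\ell \leq L^2$. Each $S_i$ is non-empty and spans every $j \in J_0$. Let $q_j \leq P^M$ be the product of the $M$ values of $q$ in these relations. We obtain vectors $v_j \in \Z^S$ with $|v_j| \leq P^M$ such that
\begin{equation}\label{model}
\psi_1(v_j) = \dots = \psi_M(v_j) = q_ja_j \quad (j \in J_0), \qquad \text{where } \psi_i(v) := \sum_{h \in S_i} v(h)a_h.
\end{equation}

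Next we weight the $v_j$ so that none of them dominates in any direction. This is a variant of outlier removal (compare \cite{dv}).

\begin{lemma}[Damping the outliers]\label{damp}
There are real weights $0 < w_j \leq P^{M+7}$, $j \in J_0$, such that the matrix $\Sigma := I + \sum_{j \in J_0} w_j^2v_jv_j^T$ satisfies
\begin{equation}\label{leverage}
w_j^2\,v_j^T\Sigma^{-1}v_j \leq L^{-6} \qquad (j \in J_0),
\end{equation}
and such that $w_j \geq P^{M+6}$ for all but at most $L^9$ indices $j$.
\end{lemma}

\begin{proof}
Begin with every weight equal to $P^{M+7}$. The eigenvalues of $\Sigma$ are then at most $1+n|S|P^{4M+14} \leq P^L$, so $\det\Sigma \leq P^{L^3}$. As long as \eqref{leverage} fails for some $j$, halve $w_j$. This multiplies $\det \Sigma$ by
\[ 1-\tfrac34 w_j^2\,v_j^T\Sigma^{-1}v_j \leq 2^{-1/L^6}. \]
Since always $\det\Sigma \geq 1$, there are at most $L^9\log_2P$ halvings. A weight falls below $P^{M+6}$ only if it is halved more than $\log_2P$ times.
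\end{proof}

Call $j \in J_0$ \emph{heavy} if $w_j \geq P^{M+6}$. We choose disjoint sets $D_1,\dots,D_M$ of heavy indices, with $|D_i| \leq \ell^2$, such that $D_i$ spans every element of $S_i$. To find $D_i$, apply Lemma \ref{robust} with $Z$ consisting of $S$, of $D_1,\dots,D_{i-1}$, and of the indices in $J_0$ which are not heavy. This is permissible because $L^2+M\ell^2+L^9 \leq n/(2\ell)$. Adding the relations for the elements of $S_i$, we get
\begin{equation}\label{cushion}
\sum_{h \in S_i} p_ha_h - \sum_{j \in D_i} u_ja_j = 0,
\end{equation}
with integers $1 \leq p_h \leq P$ and $|u_j| \leq P^2$.

\begin{lemma}[Approximately equal sums]\label{approx}
There are a partition $J_0 = J_1 \cup \dots \cup J_M$ with $D_i \subseteq J_i$, and positive integers $\mu_j$ with $w_j/2 \leq \mu_j \leq 2P^{M+7}$, such that the vectors $y_i := \sum_{j \in J_i}\mu_jv_j$ satisfy $|y_i-y_1| \leq P^{M+2}$ for all $i$.
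\end{lemma}

\begin{proof}
Put $z_j := w_j\Sigma^{-1/2}v_j$. Then $\|z_j\|_2 \leq L^{-3}$ and $\sum_j z_jz_j^T = I-\Sigma^{-1}$. Taking traces, $\sum_j\|z_j\|_2^2 \leq L^2$. Let $\bar z := M^{-1}\sum_j z_j$, and given a partition of $J_0$ write
\[ b_i := \sum_{j \in J_i}z_j - \bar z, \qquad Q_i := \sum_{j \in J_i}z_jz_j^T, \qquad Q_i' := Q_i - \frac{I-\Sigma^{-1}}{M}. \]
If each index is placed in a uniformly random part, independently of the others, then
\[ \E\sum_i\|b_i\|_2^2 \leq \sum_j\|z_j\|_2^2 \leq L^2, \qquad \E\sum_i\|Q_i'\|_2^2 \leq \sum_j\|z_j\|_2^4 \leq L^{-4}. \]
By Markov's inequality, some partition has $\|b_i\|_2 \leq 2L$ and $\|Q_i'\|_2 \leq 2L^{-2}$ for all $i$. Now move each $D_i$ into $J_i$. At most $M\ell^2 \leq L^3$ indices move, so afterwards $\|b_i\|_2 \leq 3L$ and $\|Q_i'\|_2 \leq 3L^{-2} \leq 1/(2M)$.

It follows that the eigenvalues of $Q_i+\Sigma^{-1}$ are at least $1/(2M)$. Hence the vector $\xi_i := -(Q_i+\Sigma^{-1})^{-1}b_i$ has $\|\xi_i\|_2 \leq 6ML \leq L^2$. For $j \in J_i$ put $w_j' := (1+z_j\cdot\xi_i)w_j$, which lies in $[w_j/2,2w_j]$. Then
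\[ \sum_{j \in J_i}w_j'v_j = \Sigma^{1/2}(\bar z+b_i+Q_i\xi_i) = \Sigma^{1/2}\bar z-\Sigma^{-1/2}\xi_i. \]
The first term on the right is independent of $i$, and the second has norm at most $L^2$. Taking $\mu_j := \lceil w_j' \rceil$, we get $|y_i-y_1| \leq 2L^2+nP^M \leq P^{M+2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
By \eqref{model}, the integer $b := \psi_i(y_1)$ does not depend on $i$. Write $b = \psi_i(y_i)+\psi_i(y_1-y_i)$ and add $P^{M+3}$ times \eqref{cushion}. With the convention that $u_j = 0$ for $j \in J_i \setminus D_i$, this gives
\[ b = \sum_{j \in J_i}\big(\mu_jq_j-P^{M+3}u_j\big)a_j + \sum_{h \in S_i}\big(P^{M+3}p_h+y_1(h)-y_i(h)\big)a_h. \]
Every coefficient here is a positive integer. On $J_i \setminus D_i$ this is clear, on $D_i$ it holds because $\mu_j \geq P^{M+6}/2$, and on $S_i$ it holds because $|y_1-y_i| \leq P^{M+2}$. Moreover every coefficient is at most $P^{2M+8} \leq H^{(4M+16)/L} \leq H^{\eps}$. We may therefore take $B_i := J_i \cup S_i$.
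\end{proof}

\appendix

\section{Small solutions of an additive equation}\label{app}

Here we prove Proposition \ref{two}. Given integers $a_1,\dots,a_n \in [1,H]$, it is enough to find a non-empty set $J \subseteq [n]$, a choice of signs, and integers $1 \leq x_j \leq H^{\eps}$ with
\begin{equation}\label{signed}
\sum_{j \in J} \pm a_jx_j^k = 0.
\end{equation}
Both signs must then occur, since the $a_j$ are positive. Schmidt \cite{schmidt-additive} proved a result of this kind when $n$ is sufficiently large in terms of $k$ and $\eps$, but we need a polynomial dependence on $1/\eps$.

The coefficients are much larger than the variables, so the circle method does not apply directly. We allow ourselves to restrict each variable to a progression and to impose further equations, and we make the choice which minimises a certain determinant. An unexpectedly large exponential sum would lead to a better choice. The device of trading a large Weyl sum for a change of lattice is due to Schmidt \cite{schmidt-frac}; a version with explicit dependence on the dimension was given by Green and Tao \cite[Appendix A]{gt-r4}. Minimising over dilations of the variables is akin to the normalisation of Davenport and Lewis \cite{dl}.

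We use the following standard estimate; see \cite[Lemma 4.4]{gt-nil}.

\begin{weyl}
There is a constant $C_0 = C_0(k) \geq 1$ with the following property. If $Q \geq 1$ and $|\E_{1 \leq \lambda \leq Q}\,e(\theta\lambda^k)| \geq \delta > 0$, then there is a positive integer $h \leq (2/\delta)^{C_0}$ with $\|h\theta\|_{\R/\Z} \leq (2/\delta)^{C_0}Q^{-k}$.
\end{weyl}

We shall multiply $n$ such sums together, and cannot afford to lose a constant factor in each. The next lemma removes this loss. Put
\[ \phi_Q(\theta) := \E_{1 \leq \lambda \leq Q}\cos(2\pi\theta\lambda^k). \]

\begin{lemma}[Weyl's inequality without a constant factor]\label{weyl-sharp}
There is a constant $C_1 = C_1(k) \geq 1$ with the following property. Suppose that $Q \geq C_1$ and $|\phi_Q(\theta)| = e^{-u} > 0$, and put $t := e^{C_1u}$. Then there is a positive integer $h \leq t$ with
\[ (Q/t)^k\,\|h^k\theta\|_{\R/\Z} \leq \sqrt{C_1u}. \]
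\end{lemma}

\begin{proof}
Suppose first that $\|\theta\|_{\R/\Z} \leq Q^{-k}/4$. Since $0 \leq \cos 2\pi x \leq 1-8x^2$ for $|x| \leq 1/4$, we have $e^{-u} \leq 1-cQ^{2k}\|\theta\|_{\R/\Z}^2$. Thus $h = 1$ will do.

Now suppose that $\|\theta\|_{\R/\Z} > Q^{-k}/4$. We claim that $u \geq c$, and in proving this we may assume that $|\phi_Q(\theta)| \geq 1/2$. Put $D := 4^{C_0}$ and $\kappa := 1/(8D^2)$. By Weyl's inequality $\theta = b/q+\beta$, with $(b,q) = 1$, $1 \leq q \leq D$ and $|\beta| \leq DQ^{-k}$. Consider the integers $\lambda \in (\kappa Q/2,\kappa Q]$, for which $|\beta|\lambda^k \leq 1/(8D)$. Those divisible by $q$ have $\cos(2\pi\theta\lambda^k) > 0$. Those congruent to $1$ modulo $q$ have $\|\theta\lambda^k\|_{\R/\Z} \geq 7/(8D)$ if $q \geq 2$, and $\|\theta\lambda^k\|_{\R/\Z} \geq (\kappa/2)^k/4$ if $q = 1$. There are at least $cQ$ integers of each kind, so $-1+c \leq \phi_Q(\theta) \leq 1-c$. This proves the claim.

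If $C_1$ is large, the claim gives $(2e^u)^{C_0} \leq t$ and $C_1u \geq 1$. Weyl's inequality now provides $h \leq t$ with $\|h\theta\|_{\R/\Z} \leq tQ^{-k}$, and then $\|h^k\theta\|_{\R/\Z} \leq t^kQ^{-k}$.
\end{proof}

Let $n \geq C\eps^{-3}$, so that in particular $n$ is large in terms of $k$. Put
\[ P := H^{\eps}, \qquad W := P^{1/8}, \qquad K := n^{1/2}, \qquad L := \eps^{-1}+k+1 \leq 2n^{1/3}. \]
If $W \leq n$ then $nH+1 \leq n^{8L+1}+1 < 2^n$. Two subsets of $[n]$ then have the same sum, and \eqref{signed} follows. We assume from now on that $W > n$.

\begin{definition}[Frames]
A \emph{frame} consists of
\begin{itemize}
\item a set $J \subseteq [n]$;
\item for each $j \in J$, a positive integer $q_j$ and a real number $P_j \geq P^{1/2}$ with $q_jP_j \leq P$;
\item a subspace $U \subseteq \R^J$, defined over $\mathbb{Q}$, which contains $(a_jq_j^k)_{j \in J}$.
\end{itemize}
We give $\R^J$ the Euclidean norm $\|\xi\|^2 := \sum_{j \in J}P_j^{2k}\xi_j^2$. Let $r := \dim U$ and $\Lambda := U \cap \Z^J$, and let $\Delta$ be the determinant of $\Lambda$ in this norm, with $\Delta = 1$ if $r = 0$. For $j \notin J$ put $P_j := P^{1/2}$. The \emph{potential} of the frame is
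\[ \Phi := \Delta\, W^{-r}\prod_{j=1}^n (P/P_j)^{1/K}. \]
\end{definition}

\begin{remark}
The variable $x_j$ will be $q_j\lambda_j$ with $1 \leq \lambda_j \leq P_j$, and $U$ is the space of linear equations to be satisfied by the numbers $\pm\lambda_j^k$.
\end{remark}

In any frame, a non-zero vector of $\Z^J$ has norm at least $P^{1/2} = W^4$. By Minkowski's theorem, every lattice $\Gamma \subseteq \Z^J$ of rank $\rho$ therefore has
\begin{equation}\label{minkowski}
\det\Gamma \geq (W^4/\sqrt n)^{\rho} \geq W^{2\rho}.
\end{equation}
The frame with $J = [n]$, $q_j = 1$, $P_j = P$ and $U = \R(a_1,\dots,a_n)$ has potential at most $\sqrt nHP^k \leq P^L$. Among frames with $\Phi \leq P^L$ there are only finitely many choices of $J$, the $q_j$ and $U$, because $\Z^J$ has finitely many sublattices of bounded determinant. The $P_j$ range over a compact set. Hence there is a frame of minimal potential, and we fix one.

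By \eqref{minkowski} we have $W^rP^{(n-|J|)/(2K)} \leq \Phi \leq P^L$. Thus $n-|J| \leq 2KL < n$, so $J$ is non-empty, and
\begin{equation}\label{frame-size}
1 \leq r \leq 8L, \qquad \Delta \leq \Phi W^r \leq W^{16L}.
\end{equation}

The next lemma records what minimality gives us.

\begin{lemma}[Stability]\label{stable}
For each $j \in J$ let $t_j \geq 1$ be real and let $h_j \leq t_j$ be a positive integer. Suppose that $T := \prod_{j \in J}t_j^{1/K} < W^{1/2}$. Put
\[ J' := \{j \in J : P_j/t_j \geq P^{1/2}\}, \]
and give $\R^{J'}$ the norm $\|\xi\|' := (\sum_{j \in J'}(P_j/t_j)^{2k}\xi_j^2)^{1/2}$. Define $\psi : U \to \R^{J'}$ by $\psi(\xi) := (h_j^k\xi_j)_{j \in J'}$, and let $U' := \psi(U)$ and $\Lambda' := U' \cap \Z^{J'}$. Then
\begin{itemize}
\item[(i)] $\|\xi\| \leq T\|\psi(\xi)\|'$ for all $\xi \in U$;
\item[(ii)] $\psi(\Lambda)$ has index at most $T$ in $\Lambda'$;
\item[(iii)] every point of $\Z^{J'}$ within $\|\cdot\|'$-distance $W^{1/2}$ of $U'$ lies in $U'$.
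\end{itemize}
\end{lemma}

\begin{proof}
The data $J'$, $h_jq_j$, $P_j/t_j$ and $U'$ form a frame, with determinant $\Delta'$ and potential $\Phi'$, say. In passing to it, the product over $j$ in the potential grows by a factor of at most $T$. Since $h_j \leq t_j$ the map $\psi$ is a contraction, and it takes $\Lambda$ into $\Lambda'$.

The kernel of $\psi$ is a rational subspace, of dimension $\rho$ say. The orthogonal projection of $\Lambda$ onto the orthogonal complement of the kernel in $U$ has determinant $\Delta/\det(\Lambda \cap \ker\psi)$, which is at most $\Delta W^{-2\rho}$ by \eqref{minkowski}. Hence $\Delta' \leq \Delta W^{-2\rho}$ and $\Phi' \leq TW^{-\rho}\Phi$. Minimality forces $\rho = 0$.

Let $\iota$ be the index in (ii), and let $\delta$ be the product of the singular values of $\psi : U \to U'$. Then $\Delta' = \delta\Delta/\iota$, so $1 \leq \Phi'/\Phi \leq T\delta/\iota$. Every singular value is at most $1$. It follows that $\iota \leq T$ and that every singular value is at least $1/T$. This proves (i) and (ii).

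Suppose that $y$ were a counterexample to (iii). Replacing $U'$ by $U'+\R y$ gives a frame of dimension $r+1$ and determinant at most $W^{1/2}\Delta'$. Its potential is at most $W^{-1/2}\Phi' \leq W^{-1/2}T\Phi < \Phi$, a contradiction.
\end{proof}

As a first application, take every $h_i$ equal to $1$, with $t_j = 2$ for a single $j$ and $t_i = 1$ for the rest. Whether or not $j \in J'$, part (i) gives $4^{-1/K}\|\xi\|^2 \leq \|\xi\|^2-\frac34P_j^{2k}\xi_j^2$. Hence
\begin{equation}\label{flat}
P_j^{2k}\xi_j^2 \leq 2\|\xi\|^2/K \qquad (\xi \in U,\ j \in J).
\end{equation}

We now carry out the circle method on the torus $U/\Lambda$, with the generating function
\[ f(\xi) := \prod_{j \in J}\phi_{P_j}(\xi_j). \]
Volumes are measured in the norm $\|\cdot\|$, so the torus has volume $\Delta$. Let $\omega_r \geq r^{-r}$ be the volume of the unit ball in $\R^r$, and put
\[ u_- := \frac{K}{200C_1}, \qquad u_+ := \frac{K\log W}{4C_1}. \]

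\begin{lemma}[Large values of $f$]\label{large}
Suppose that $u_- \leq u \leq u_+$, and that $\xi \in U$ has $|f(\xi)| \geq e^{-u}$. Then there are a positive integer $\iota \leq e^{C_1u/K}$ and a point $\zeta \in \iota^{-1}\Lambda$ with
\[ \|\xi-\zeta\| \leq e^{C_1u/K}\sqrt{C_1u}. \]
\end{lemma}

\begin{proof}
Write $|\phi_{P_j}(\xi_j)| = e^{-u_j}$, so that $\sum_j u_j \leq u$. Let $t_j = e^{C_1u_j}$ and $h_j$ be given by Lemma \ref{weyl-sharp}. Lemma \ref{stable} applies to these, with $T \leq e^{C_1u/K} \leq W^{1/4}$. Let $y \in \Z^{J'}$ be obtained by rounding each coordinate of $\psi(\xi)$ to a nearest integer. Then
\[ \|\psi(\xi)-y\|' \leq \sqrt{C_1u} \leq \sqrt{K\log W} \leq W^{1/2}, \]
because $K < W^{1/2}$. By Lemma \ref{stable}(iii), $y = \psi(\zeta)$ for some $\zeta \in U$. Let $\iota$ be the index in part (ii). Then $\iota y \in \psi(\Lambda)$, and so $\iota\zeta \in \Lambda$ as $\psi$ is injective. Part (i) gives the bound on $\|\xi-\zeta\|$.
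\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
Let $X \in \Z^J$ be the random vector with coordinates $\pm\lambda_j^k$, where the signs and the integers $\lambda_j \in [1,P_j]$ are all uniform and independent. Then $f(\xi) = \E\, e(\sum_j\xi_jX_j)$. Consequently $\Delta^{-1}\int_{U/\Lambda}f$ is the probability that $\sum_j\xi_jX_j = 0$ for every $\xi \in U$. Since $U$ contains $(a_jq_j^k)_{j \in J}$, this event gives a solution of \eqref{signed} with $x_j = q_j\lambda_j \leq P$. It therefore suffices to show that $\int_{U/\Lambda}f > 0$.

First we show that $f$ is positive wherever $|f| \geq e^{-u_-}$. At such a point $\xi$, Lemma \ref{large} applies with $e^{C_1u_-/K} < 2$. It gives $\zeta \in \Lambda$ with $\|\xi-\zeta\|^2 \leq 4C_1u_- = K/50$. By \eqref{flat} we have $P_j^k|\xi_j-\zeta_j| \leq 1/5$ for every $j \in J$. As $\zeta_j$ is an integer, all the cosines in $\phi_{P_j}(\xi_j)$ are positive.

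Next we bound the contribution of the remaining points. For any $T \geq 1$, the torus has at most $T^{r+1}$ points of order at most $T$. So for $u_- \leq u \leq u_+$, Lemma \ref{large} gives
\[ \operatorname{vol}\{|f| \geq e^{-u}\} \leq \omega_r\,e^{(2r+1)C_1u/K}(C_1u)^{r/2} \leq \omega_re^{u/2}. \]
The last step holds for large $n$, since $r \leq 16n^{1/3}$, $K = n^{1/2}$ and $u \gg n^{1/2}$. For the same reasons, \eqref{frame-size} gives
\[ \Delta e^{-u_+} \leq W^{16L-K/(4C_1)} \leq e^{-u_-} \leq \omega_re^{-u_-/2}. \]
Therefore
\begin{equation}\label{tail}
\int_{|f| < e^{-u_-}}|f| \leq \int_{u_-}^{u_+}\omega_re^{-u/2}\,du+\Delta e^{-u_+} \leq 3\omega_re^{-u_-/2}.
\end{equation}

Finally, the ball $\|\xi\| \leq 1/10$ embeds in $U/\Lambda$. On it we have $f(\xi) \geq 1-2\pi^2\|\xi\|^2 \geq 1/2$, because $\phi_{P_j}(\xi_j) \geq 1-2\pi^2P_j^{2k}\xi_j^2$. This ball contributes at least $\frac12 10^{-r}\omega_r$, which exceeds the right-hand side of \eqref{tail} when $n$ is large. Hence $\int_{U/\Lambda}f > 0$. This proves Proposition \ref{two}, and with it Theorems \ref{main} and \ref{small}.
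\end{proof}

\begin{thebibliography}{99}

\bibitem{birch} B. J. Birch, \emph{Homogeneous forms of odd degree in a large number of variables}, Mathematika \textbf{4} (1957), 102--105.

\bibitem{brauer} R. Brauer, \emph{A note on systems of homogeneous algebraic equations}, Bull. Amer. Math. Soc. \textbf{51} (1945), 749--755.

\bibitem{chow} S. Chow, \emph{Cubic diophantine inequalities for split forms}, Monatsh. Math. \textbf{175} (2014), 213--225.

\bibitem{dl} H. Davenport and D. J. Lewis, \emph{Simultaneous equations of additive type}, Philos. Trans. Roy. Soc. London Ser. A \textbf{264} (1969), 557--595.

\bibitem{dw} R. Dietmann and T. D. Wooley, \emph{Systems of cubic forms: semistability, minimal models and local solubility}, preprint, arXiv:2612.43720.

\bibitem{dk} V. L. Dol'nikov and R. N. Karasev, \emph{Dvoretzky type theorems for multivariate polynomials and sections of convex bodies}, Geom. Funct. Anal. \textbf{21} (2011), 301--318.

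\bibitem{dv} J. Dunagan and S. Vempala, \emph{Optimal outlier removal in high-dimensional spaces}, J. Comput. System Sci. \textbf{68} (2004), 335--373.

\bibitem{er} P. Erd\H{o}s and R. Rado, \emph{Intersection theorems for systems of sets}, J. London Math. Soc. \textbf{35} (1960), 85--90.

\bibitem{es} P. Erd\H{o}s and A. S\'ark\"ozy, \emph{Arithmetic progressions in subset sums}, Discrete Math. \textbf{102} (1992), 249--264.

\bibitem{freeman-one} D. E. Freeman, \emph{One cubic Diophantine inequality}, J. London Math. Soc. (2) \textbf{61} (2000), 25--35.

\bibitem{freeman-systems} D. E. Freeman, \emph{Systems of cubic Diophantine inequalities}, J. Reine Angew. Math. \textbf{570} (2004), 1--46.

\bibitem{gt-r4} B. Green and T. Tao, \emph{New bounds for Szemer\'edi's theorem, II: A new bound for $r_4(N)$}, in Analytic number theory: essays in honour of Klaus Roth, Cambridge Univ. Press, 2009, 180--204.

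\bibitem{gt-nil} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2) \textbf{175} (2012), 465--540.

\bibitem{hilbert} D. Hilbert, \emph{Beweis f\"ur die Darstellbarkeit der ganzen Zahlen durch eine feste Anzahl $n$-ter Potenzen (Waringsches Problem)}, Math. Ann. \textbf{67} (1909), 281--300.

\bibitem{klv} E. Knill, R. Laflamme and L. Viola, \emph{Theory of quantum error correction for general noise}, Phys. Rev. Lett. \textbf{84} (2000), 2525--2528.

\bibitem{klp} G. Kuperberg, S. Lovett and R. Peled, \emph{Probabilistic existence of regular combinatorial structures}, Geom. Funct. Anal. \textbf{27} (2017), 919--972.

\bibitem{lsz} A. Lampert, A. Snowden and T. Ziegler, \emph{Polynomial bounds for Birch's theorem}, preprint, arXiv:2512.00697.

\bibitem{peck} L. G. Peck, \emph{Diophantine equations in algebraic number fields}, Amer. J. Math. \textbf{71} (1949), 387--402.

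\bibitem{pitman} J. Pitman, \emph{Cubic inequalities}, J. London Math. Soc. \textbf{43} (1968), 119--126.

\bibitem{schmidt-frac} W. M. Schmidt, \emph{Small fractional parts of polynomials}, CBMS Regional Conference Series in Mathematics 32, Amer. Math. Soc., 1977.

\bibitem{schmidt-additive} W. M. Schmidt, \emph{Small zeros of additive forms in many variables. II}, Acta Math. \textbf{143} (1979), 219--232.

\bibitem{schmidt-odd} W. M. Schmidt, \emph{Diophantine inequalities for forms of odd degree}, Adv. Math. \textbf{38} (1980), 128--151.

\bibitem{schmidt-book} W. M. Schmidt, \emph{Diophantine approximation}, Lecture Notes in Mathematics 785, Springer, 1980.

\bibitem{tverberg} H. Tverberg, \emph{A generalization of Radon's theorem}, J. London Math. Soc. \textbf{41} (1966), 123--128.

\bibitem{wooley} T. D. Wooley, \emph{An explicit version of Birch's theorem}, Acta Arith. \textbf{85} (1998), 79--96.

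\end{thebibliography}

\end{document}
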